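\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ques}[theo]{Question}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\wt}{\widetilde}

\title{Involutions, metabelian covers, and the smooth 4-genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a lower bound of Casson--Gordon type for the smooth 4-genus that is effective on topologically slice knots. The signature is replaced by the 10/8-inequality of real Seiberg--Witten theory, applied to involutions of metabelian covers. For every $g\geq 1$ we obtain topologically slice, strongly negative amphichiral knots of smooth 4-genus exactly $g$ whose positive and negative clasp numbers vanish. This answers all three parts of a question of A.~N.~Miller. We also obtain topologically slice knots of every smooth 4-genus that are $h$-bipolar for all $h$, which answers a question of Cha, Miller and Powell.
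\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

We give a lower bound for the smooth 4-genus $g_4$ that applies to topologically slice knots of finite concordance order, and to topologically slice knots arbitrarily deep in the bipolar filtration. It combines the covering spaces of Casson and Gordon \cite{CG} with real Seiberg--Witten theory.

Real Seiberg--Witten theory concerns the solutions fixed by an anti-linear lift of an involution $\iota$. Let $b^+_\iota$ be the number of $\iota$-invariant positive directions of the intersection form. The principle behind the work of Konno, Miyazawa and Taniguchi \cite{KMT2} is that $b^+-b^+_\iota$ takes over the role of $b^+$. An indefinite manifold thus behaves like a negative definite one when its positive part is invariant. We use this principle for spin manifolds. There it takes the form of a 10/8-type inequality, due to Kato \cite{Ka} for closed manifolds and extended to manifolds with boundary and to links in \cite{KMT1,KMT2}. The theory for free involutions is due to Nakamura \cite{Na}.

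The applications to knots in \cite{KMT1,KMT2,KPT} use cyclic branched covers. We use metabelian covers for the following reason. Additive invariants, such as $\tau$, $s$, $\Upsilon$ and the real Fr\o yshov invariant of \cite{KMT2}, vanish on knots of finite order. Gilmer's genus bound \cite{Gi} escapes this, because it depends on a character. But it holds for locally flat surfaces, so it vanishes on topologically slice knots. We keep the character and replace the signature by a smooth obstruction.

\subsection{A constraint on spin 4-manifolds with $\Z_4$-covers}

Unless stated otherwise, manifolds are smooth, compact and oriented. We write $M(K)$ for the 0-surgery on a knot $K$. Let $D$ be the positive untwisted Whitehead double of the right-handed trefoil, and let $D_m$ be the connected sum of $m$ copies of $D$. Gauge theory enters only through the following statement.

\begin{theo}\label{theo: constraint}
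Let $m$ be a positive multiple of $3$. Let $X$ be a spin 4-manifold whose oriented boundary consists of $k$ copies of $M(D_m)$. Suppose that $\chi\in H^1(X;\Z_4)$ is odd on the meridian of each boundary component, and let $\wt X$ be the double cover defined by $\chi$ mod $2$. Then
\[
b_2(\wt X)\geq \frac{km}{2}.
\]
\end{theo}

\begin{rem}
The theorem fails for topological manifolds, since $D_m$ is topologically slice \cite{FQ}. In the proof we close up $\wt X$ by a cap in which each summand $D$ contributes $-32/3$ to the signature and at least $3$ to $b^+$. Furuta's inequality \cite{Fu} gains nothing from such a cap. However, all these positive directions are invariant, so the real inequality ignores them.
\end{rem}

\subsection{Applications to knots of order two}

A knot is \emph{strongly negative amphichiral} if an orientation-reversing involution of $S^3$ preserves it and reverses its orientation. Such a knot has concordance order at most two, and it is smoothly rationally slice \cite{Kaw}. Let $c_4^+(K)$ and $c_4^-(K)$ be the least numbers of positive and of negative double points, respectively, of a generically immersed disk in $B^4$ bounded by $K$. Miller constructed strongly negative amphichiral knots with $c_4^\pm=0$ and large topological 4-genus, and asked for a smooth analogue.

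\begin{ques}[{\cite[Question 1.5]{Mi}}]
Given $g$, is there a topologically slice knot $K$ with $g_4(K)>g$ such that (1) $K$ has order two in the smooth concordance group? (2) $K$ is smoothly rationally slice? (3) $c_4^+(K)=c_4^-(K)=0$?
\end{ques}

Topologically slice knots of order two were found by Hedden, Kim and Livingston \cite{HKL}, and studied further by Chen \cite{Ch}. Hom, Kang and Park \cite{HKP} found a $\Z^\infty$ of knots that are both topologically and rationally slice. These results obstruct sliceness. We show that the three conditions can hold together, with any prescribed 4-genus.

\begin{theo}\label{theo: torsion}
For every $g\geq1$ there are knots $K_1,K_2,\dots$ with $g_4(K_a)=g$ such that every non-empty connected sum $K$ of distinct $K_a$'s has the following properties.
\begin{itemize}
\item[(i)] $K$ is topologically slice and $g_4(K)\geq g$.
\item[(ii)] $K$ is strongly negative amphichiral. Hence it has order two and is smoothly rationally slice.
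\item[(iii)] $c_4^+(K)=c_4^-(K)=0$.
\end{itemize}
In particular the $K_a$ generate a subgroup $\Z_2^\infty$ of the smooth concordance group.
\end{theo}

The knots are Miller's sums of satellites of the figure-eight knot, with the topologically slice companions used in \cite{HKL}. The device of letting the companions grow rapidly is also taken from \cite{Mi}.

The bound persists in spin 4-manifolds. For earlier uses of 10/8-type inequalities in slicing problems, see \cite{DV,MMP,KMT1}.

\begin{theo}\label{theo: spin}
Let $X$ be a closed connected spin 4-manifold with $H_1(X;\Z)=0$, and let $K_a$ be as in Theorem~\ref{theo: torsion}. Every connected null-homologous surface in $X\setminus\operatorname{int}B^4$ bounded by $K_a$ has genus at least $g-b_2(X)/2$.
\end{theo}

\subsection{Applications to bipolar knots}

Following Cochran, Harvey and Horn \cite{CHH}, a knot is \emph{$h$-positive} if it bounds a disk $\Delta$ in a simply connected positive definite 4-manifold $V$ with $\partial V=S^3$, such that $H_2(V)$ has a basis of disjoint surfaces in $V\setminus\Delta$ whose fundamental groups map into the $h$-th derived subgroup of $\pi_1(V\setminus\Delta)$. It is \emph{$h$-bipolar} if both it and its mirror image are $h$-positive.

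Cha and Kim \cite{CK} found topologically slice $h$-bipolar knots of infinite order for every $h$. Cha, Miller and Powell found 2-bipolar knots of large topological 4-genus. They posed the next question, noting that it seemed to be unknown even for $h=0$.

\begin{ques}[{\cite[Question 1.4]{CMP}}]
Are there topologically slice $h$-bipolar knots of large smooth 4-genus?
\end{ques}

\begin{theo}\label{theo: bipolar}
For every $g\geq1$ there is a topologically slice knot $K$ with $g_4(K)=g$ that is $h$-bipolar for all $h$.
\end{theo}

\subsection{Structure of the paper}

Section~\ref{sec: involution} constructs the cap and proves Theorem~\ref{theo: constraint}. Section~\ref{sec: fillings} turns that theorem into an inequality for satellite knots equipped with characters. Section~\ref{sec: applications} finds suitable characters and proves Theorems~\ref{theo: torsion}, \ref{theo: spin} and~\ref{theo: bipolar}.

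\section{Involutions of odd type}\label{sec: involution}

\subsection{The real 10/8-inequality}

Let $\iota$ be an involution of a connected manifold that preserves the orientation and a spin structure. Its two lifts to the spin bundle have the same square $\pm1$. We call $\iota$ \emph{odd} if this square is $-1$, and \emph{even} otherwise. In dimension four, an involution with fixed points is odd exactly when its fixed set has codimension two \cite{AB}.

\begin{theo}[{\cite{Ka}, \cite[Theorem 1.1(iv)]{KMT1}}]\label{theo: Kato}
Let $Z$ be a closed connected spin 4-manifold with $b_1(Z)=0$, and let $\iota$ be an odd involution with non-empty fixed set. Then
\begin{equation}\label{eq: Kato}
b^+(Z)-b^+_\iota(Z)\geq-\frac{\sigma(Z)}{16}.
\end{equation}
\end{theo}

\begin{lem}\label{lem: b1}
The inequality \eqref{eq: Kato} holds without the assumption $b_1(Z)=0$.
\end{lem}

\begin{proof}
Write $b_1^-$, $e^-$ and $\sigma^-$ for the first Betti number, Euler characteristic and signature of the anti-invariant rational homology. The left side of \eqref{eq: Kato} equals $(e^-+\sigma^-)/2+b_1^-$. Equivariant surgery changes neither $\sigma$ nor $\sigma^-$.

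If $b_1^->0$, choose an embedded loop $\gamma$ disjoint from $\iota\gamma$ with $[\gamma]\neq[\iota\gamma]$ rationally. Do surgery on $\gamma$ with the spin framing, and on $\iota\gamma$ with the image framing. The spin structure and the lift of $\iota$ extend. This lowers $b_1^-$ by one and raises $e^-$ by two, so both sides of \eqref{eq: Kato} are unchanged.

If $b_1^-=0$ and $b_1>0$, choose a generic arc $\alpha$ from a point $x$ to $\iota x$ such that the circle $\alpha\cup\iota\alpha$ is rationally essential. It has a neighborhood $S^1\times B^3$ on which $\iota(z,y)=(-z,y)$. For the spin structure given by the product framing this involution is even. So our spin structure is the other one, which extends over $B^2\times S^2$. Surgery on the circle, with $\iota$ extended by rotating $B^2$, lowers $b_1$ and leaves the anti-invariant homology unchanged. Repeating these steps reduces the lemma to Theorem~\ref{theo: Kato}.
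\end{proof}

\begin{defi}
A \emph{$\Z_4$-spin structure} on a manifold $X$ is a spin structure together with a class $\chi\in H^1(X;\Z_4)$. We write $\wt X$ for the double cover defined by $\chi$ mod $2$, and $\iota$ for its deck transformation.
\end{defi}

For the pulled-back spin structure on $\wt X$, the involution $\iota$ has a lift with square $1$. The $\Z_4$-cover of $X$ is a double cover of $\wt X$, so it defines a real line bundle on which $\iota$ has a lift with square $-1$. Twisting the pulled-back spin structure by this line bundle gives the \emph{twisted spin structure} on $\wt X$. For this structure $\iota$ is odd.

\subsection{A cap for the Whitehead double}

Let $T$ be the right-handed trefoil, with exterior $E_T$, and put $Y=S^3_{1/2}(T)$. Let $P\cup\eta$ be the Whitehead link, with the clasp chosen so that $+1$-surgery on $\eta$ turns $P$ into $T$. Regard $\eta$ as a knot in $M(P)=S^1\times S^2$. Then $M(D)$ is obtained by replacing a tubular neighborhood of $\eta$ with $E_T$, where meridians and longitudes are matched by $\mu_T=\lambda_\eta$ and $\lambda_T=\mu_\eta$.

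In the double cover of $S^1\times S^2$, the knot $\eta$ lifts to two null-homologous knots with linking number $2$, and a framing $f$ lifts to $f-2$ on each. (The two lifted clasps give linking number $\pm2$. The sign is determined by taking $f=1$ and using $\det T=3$.)

Let $Q_0$ be $S^1\times B^3$ with a 2-handle attached along $\eta$ with framing $2$, and put $N=\partial Q_0$. The intersection forms of $Q_0$ and of its connected double cover $\wt Q_0$ are
\begin{equation}\label{eq: forms}
(2)\qquad\text{and}\qquad\begin{pmatrix}0&2\\2&0\end{pmatrix}.
\end{equation}
The deck transformation exchanges the two basis vectors. Thus the positive direction of $\wt Q_0$ is invariant and the negative direction is anti-invariant.

\begin{lem}\label{lem: Q}
There is a cobordism $Q$ from $M(D)$ to $N\sqcup Y$ with the following properties.
\begin{itemize}
\item[(i)] Every $\Z_4$-spin structure on $M(D)$ extends over $Q$, and the induced structure on $N$ extends over $Q_0$.
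\item[(ii)] If $\chi$ is odd on the meridian, then $\sigma(\wt Q)=0$ and the anti-invariant intersection form of $\wt Q$ is negative definite.
\end{itemize}
\end{lem}

\begin{proof}
Attach a 2-handle to $M(D)\times[0,1]$ along the curve
\[
c=\mu_T+2\lambda_T=\lambda_\eta+2\mu_\eta
\]
on $\partial E_T$, with the framing given by this torus. The new boundary is the connected sum of the Dehn fillings of the two sides along $c$, which is $N\#Y$. Attach a 3-handle along the summing sphere to obtain $Q$.

Replacing $E_T$ by a solid torus with meridian $\lambda_T$ changes neither homology nor linking numbers, in $M(D)$ or in its double cover. It turns $c$ into $\eta$ with framing $2$. Hence $H_1(M(D))\to H_1(Q)$ is an isomorphism, and the forms of $Q$ and $\wt Q$ are those of \eqref{eq: forms} together with one invariant null class from the boundary. This proves (ii). It also shows that $Q$ is spin and that every structure on $M(D)$ extends.

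Since $\lambda_T$ bounds a surface in $E_T$, the restriction of such a structure to the exterior of $\eta$ extends over $S^1\times S^2$, and therefore over $Q_0$. The two structures so obtained on $N$ agree on the exterior of $\eta$, so they are equal.
\end{proof}

\begin{lem}\label{lem: plumbing}
Give $N$ the restriction of a $\Z_4$-spin structure on $Q_0$ for which $\chi$ is odd on the generator of $H_1(Q_0)$. Then $-\wt N$, with its involution and twisted spin structure, bounds a spin 4-manifold $\wt\Gamma$ with an odd involution having fixed points. Moreover $\sigma(\wt\Gamma)=0$, and the anti-invariant intersection form of $\wt\Gamma$ is negative definite.
\end{lem}

\begin{proof}
We first identify $N$. The Whitehead link arises from the Borromean rings by $\pm1$-surgery on one component. An integral surgery on the Borromean rings with one coefficient zero is a torus bundle, so $N$ is a torus bundle. If its monodromy has trace $\theta$, the torsion subgroups of $H_1(N)$ and $H_1(\wt N)$ have orders $|2-\theta|$ and $|4-\theta^2|$. By \eqref{eq: forms} these orders are $2$ and $4$. Thus $\theta=0$, the monodromy has order four, and $N$ is the Seifert manifold of Euler number zero over $S^2(2,4,4)$.

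Let $\Gamma$ be the plumbing of spheres with a central vertex of weight $0$ and three leaves of weights $4,4,-2$. It has signature $1$, and $-N=\partial(\epsilon\Gamma)$ for some sign $\epsilon$. A generator of $H^1(\partial\Gamma;\Z)$ takes the values $-4,1,1,-2$ on the meridians of the four vertices. So $\wt N\to N$ extends to the double cover $\wt\Gamma\to\Gamma$ branched along the two spheres of square $4$.

The manifold $\wt\Gamma$ is the plumbing with central weight $0$ and leaves of weights $2,2,-2,-2$, and it has signature $0$. The involution rotates the central sphere, fixes the two spheres of square $2$, and exchanges the two spheres of square $-2$. The anti-invariant homology is spanned by the difference of the last two, which has square $-4$. The signature formula for the branched double cover of the closed manifold $Q_0\cup\epsilon\Gamma$ reads
\[
0=2(1+\epsilon)-\tfrac12\cdot8\epsilon .
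\]
Hence $\epsilon=1$.

It remains to compare spin structures. Those on $\partial\wt\Gamma$ correspond, equivariantly, to the characteristic sets of vertices. These are the sets $w$ consisting of an even number of leaves, and the Rokhlin invariant of $w$ is $-w\cdot w$ mod $16$. The four invariant sets have $w\cdot w=0,4,-4,0$. So exactly two invariant spin structures have Rokhlin invariant zero, and one of them ($w=\emptyset$) extends over $\wt\Gamma$.

The pulled-back and the twisted spin structure on $\wt N$ are distinct and invariant. Both extend over $\wt Q_0$, which has signature zero. Therefore one of them extends over $\wt\Gamma$. The fixed set in $\wt\Gamma$ has codimension two, so the involution is odd, and the structure that extends is the twisted one.
\end{proof}

\subsection{Proof of the constraint}

\begin{proof}[Proof of Theorem~\ref{theo: constraint}]
We may assume that $X$ is connected and $k>0$.

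Gluing $M(K)\times[0,1]$ to $M(K')\times[0,1]$ along the surgery solid tori at level $1$ gives a cobordism between $M(K)\sqcup M(K')$ and $M(K\#K')$. By iterating we get a spin cobordism from $M(D_m)$ to $m$ copies of $M(D)$. Its first homology is $\Z$, generated by any of the meridians, so every $\Z_4$-spin structure on $M(D_m)$ extends. The second homology of its double cover is invariant and is carried by the boundary.

Attach this cobordism to each boundary component of $X$, and then attach $km$ copies of $Q$. The boundary now consists of $km$ copies of $N\sqcup Y$.

The manifold $Y$ bounds the nucleus of the $K3$ surface, which is given by a $0$-framed $T$ and a $(-2)$-framed meridian. The $K3$ surface contains three disjoint nuclei \cite{GM}. Their complement is spin and negative definite, with signature $-16$ and boundary three copies of $-Y$. Attach $km/3$ copies of this complement, with $\chi=0$ on them.

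Now take the double cover with its twisted spin structure. Close it up with $km$ copies of $\wt\Gamma$, choosing the sign of the lift of the involution on each copy to match. The result is a closed connected spin manifold $Z$ with an odd involution having fixed points.

The 3-manifolds along which the pieces of $Z$ are glued have no anti-invariant rational homology in degrees $1$ and $2$. So the anti-invariant form of $Z$ is the orthogonal sum of those of the pieces. By Lemmas~\ref{lem: Q} and~\ref{lem: plumbing},
\[
b^+(Z)-b^+_\iota(Z)\leq b_2(\wt X),\qquad
\sigma(Z)=\sigma(\wt X)-\frac{32km}{3}.
\]
Lemma~\ref{lem: b1} gives $\frac{17}{16}b_2(\wt X)\geq\frac23km$, which implies the theorem.
\end{proof}

\section{Spin fillings of knots and a Casson--Gordon type inequality}\label{sec: fillings}

Put $\Lambda=\Z[t^{\pm1}]$ and $\Lambda_\Q=\Q[t^{\pm1}]$. We write $e(\cdot)$ for the Euler characteristic.

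\subsection{Spin fillings}

\begin{defi}
A \emph{spin filling} of a knot $K$ is a connected spin 4-manifold $W$ with $\partial W=M(K)$ such that $H_1(M(K))\to H_1(W)$ is an isomorphism.
\end{defi}

A spin filling has $b_3(W)=0$, so $e(W)=b_2(W)$. The next two lemmas are standard in character; compare \cite{Cha,CMP}.

\begin{lem}\label{lem: surface}
Let $X$ be a closed connected spin 4-manifold with $H_1(X;\Z)=0$. Suppose that $K$ has Arf invariant zero and bounds a connected null-homologous surface $S$ of genus $g$ in $X\setminus\operatorname{int}B^4$. Then $K$ has a spin filling $W$ with $b_2(W)=2g+b_2(X)$. If $S$ is a Seifert surface pushed into $B^4$, then $\pi_1(W)=\Z$.
\end{lem}

\begin{proof}
Attach a 0-framed 2-handle along $K$, and close up $S$ to a surface $\hat S$. This surface has zero intersection number with every class. So its exterior is a spin manifold with boundary $M(K)\sqcup(\hat S\times S^1)$ whose first homology is $\Z$, generated by the meridian. Choose the product structure so that $H_1(\hat S)$ maps to zero.

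A hypersurface dual to the generator of $H^1$ is a spin cobordism from a capped Seifert surface of $K$ to $\hat S$. Hence the spin structure on $\hat S$ has Arf invariant zero, and it extends over some handlebody $H$. Glue in $H\times S^1$ to obtain $W$. Then $e(W)=(2+b_2(X))-(2-2g)$. The last assertion holds because the exterior of a pushed-in Seifert surface has fundamental group $\Z$.
\end{proof}

\begin{lem}\label{lem: rank}
Let $W$ be a spin filling of $K$. Suppose that $H_1(M(K);\Lambda_\Q)$ is annihilated by a polynomial of degree $\delta$, and let $\mathcal I$ be its image in $H_1(W;\Lambda_\Q)$. Then
\[
2\dim_\Q\mathcal I\geq\dim_\Q H_1(M(K);\Lambda_\Q)-\delta\, b_2(W).
\]
\end{lem}

\begin{proof}
Write $M=M(K)$ and take all coefficients in the principal ideal domain $\Lambda_\Q$. The modules $H_*(M)$, $H_1(W)$ and $H_1(W,M)=H_1(W)/\mathcal I$ are torsion. By duality $H_3(W)=0$, so $H_2(W,M)$ has rank $e(W)=b_2(W)$. By universal coefficients $H^1(W)\to H^1(M)$ is an isomorphism. Dually $H_3(W,M)\to H_2(M)$ is onto, so $H_2(W)\to H_2(W,M)$ is injective.

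By duality and universal coefficients, the torsion submodules of $H_2(W,M)$ and $H_2(W)$ have dimensions $\dim H_1(W)$ and $\dim H_1(W,M)$. So the torsion of $H_2(W,M)$ has image of dimension $\dim\mathcal I$ in $H_1(M)$. A free complement has image of dimension at most $\delta\, b_2(W)$. These two images span the kernel of $H_1(M)\to\mathcal I$, and the inequality follows.
\end{proof}

\subsection{Satellites and characters}

A \emph{pattern} is a knot $R$ together with a two-component unlink $\eta^+\cup\eta^-$ disjoint from a Seifert surface of $R$. Let $R(J,J')$ be the satellite obtained by tying $J$ into the strands passing through $\eta^+$ and $J'$ into those passing through $\eta^-$, without twisting. Put
\[
R[m]=R(D_m,-D_m),\qquad A=H_1(M(R);\Lambda).
\]
The curves $\eta^\pm$ define elements of $A$ up to multiplication by $\pm t^j$. The Alexander module of $R[m_1]\#\cdots\#R[m_n]$ is $A^n$.

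A finitely generated $\Lambda$-module $H$ with $(t-1)H=H$ has finite quotients $H/2^\kappa H$, because $H/2H$ is a torsion module over $\mathbb F_2[t^{\pm1}]$. So if a homomorphism $\psi\colon A\to\Q/\Z$ satisfies $8\psi=0$, the sequences $\psi(t^j\eta^\pm)$ are periodic. Let $\rho^\pm_q(\psi)$ be the proportion of their terms that have order $q$.

\begin{defi}
Suppose that $8\psi=0$, that $\rho_2^+(\psi)=\rho_2^-(\psi)$, and that $\rho_8^+(\psi)=\rho_8^-(\psi)$. We call $\psi$ \emph{balanced} if $\rho_4^+(\psi)=\rho_4^-(\psi)$, and \emph{skew} otherwise.
\end{defi}

\begin{theo}\label{theo: inequality}
For every pattern $R$ and every $n\geq1$ there is a constant $C(n)$ with the following property. Let $m_1,\dots,m_n$ be positive multiples of $3$, and let $W$ be a spin filling of $K=R[m_1]\#\cdots\#R[m_n]$ with $b_2(W)\leq n$. Let
\[
\psi=(\psi_1,\dots,\psi_n)\colon A^n\to\Q/\Z
\]
satisfy $2^{n+2}\psi=0$ and vanish on the kernel of $A^n\to H_1(W;\Lambda)$. If $\psi_i$ is skew and $\psi_j$ is balanced for all $j>i$, then
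\[
m_i\leq C(n)\Bigl(1+\sum_{j<i}m_j\Bigr).
\]
\end{theo}

\subsection{Proof of the inequality}

In this proof $C$ denotes constants that depend only on the pattern and on $n$.

\subsubsection*{Step 1: separating the companions}

We use the usual cobordism for satellites; see \cite{CHL}. Let $R'$ be the connected sum of $n$ copies of $R$, with curves $\eta_j^\pm$. Form $E$ from $M(R')\times[0,1]$ and the manifolds $M(\pm D_{m_j})\times[0,1]$ by identifying, at level $1$, a tubular neighborhood of $\eta_j^\pm$ with the surgery solid torus of $M(\pm D_{m_j})$. The new boundary component is $M(K)$, and $e(E)=0$. The curves $\eta_j^\pm$ are null-homologous. So, by Mayer--Vietoris, both $M(K)\to E$ and $M(R')\to E$ induce isomorphisms on $H_1$ with coefficients in $\Z$ and in $\Lambda$.

Call the spin structure on a 0-surgery \emph{standard} if it extends over the trace of the surgery. The standard structures agree on the identified solid tori, so $E$ is spin. Its two spin structures restrict to the two on $M(K)$. Both are standard on each $M(\pm D_{m_j})$, since the generator of $H^1(E;\Z_2)$ vanishes there. Hence $V=W\cup_{M(K)}-E$ is spin, with
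\[
\partial V=M(R')\sqcup\bigsqcup_{j}\bigl(M(D_{m_j})\sqcup-M(D_{m_j})\bigr),
\]
and its spin structure is standard on each $\pm M(D_{m_j})$. We have $e(V)\leq n$ and $H_1(V)=\Z$. Put $H=H_1(V;\Lambda)=H_1(W;\Lambda)$. The meridian of $\pm D_{m_j}$ represents the image of $\eta^\pm_j$ in $H$.

\subsubsection*{Step 2: the covers}

The character $\psi$ descends to the image $H'$ of $A^n$ in $H$. By the Artin--Rees lemma, $H'\cap2^\kappa H\subset2^{n+2}H'$ for large $\kappa$. As $\Q/\Z$ is divisible, $\psi$ extends to a character $\Psi$ of the finite 2-group $H/2^\kappa H$. Since $\psi_i$ is skew, the image of $\Psi$ has order $4d$ for some power $d\geq1$ of two.

Let $r_0$ be the order of $t$ on $A/2^{n+2}A$. Let $r$ be a common multiple of $r_0$ and the order of $t$ on $H/2^\kappa H$. The $r$-fold cyclic cover $V_r$ of $V$ has
\[
H_1(V_r)=H/(t^r-1)H\oplus\Z,
\]
where the second summand is generated by the preimage of a meridian of $R'$. Extend $\Psi$ by zero on that summand. Let $U\to V_r$ be the $d$-fold cyclic cover defined by $4\Psi$. On $U$ the character $\Psi$ takes values in $\frac14\Z/\Z=\Z_4$. With the pulled-back spin structure, this gives $U$ a $\Z_4$-spin structure. Its double cover $\wt U$ is the cover of $V_r$ defined by $\Psi$, and has degree $2dr$ over $V$.

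We claim that, for $r$ sufficiently large,
\begin{equation}\label{eq: Betti}
b_2(\wt U)+b_1(\partial\wt U)\leq Cdr .
\end{equation}
The argument follows Casson and Gordon \cite{CG}. Let $V_\infty$ be the infinite cyclic cover of $V$, and let $V_\Psi\to V_\infty$ be the cover defined by $\Psi$. It is a tower of double covers and $H_1(V_\infty;\mathbb F_2)$ is finite. By the Gysin sequence $H_1(V_\Psi;\mathbb F_2)$ is finite too.

The group $H_1(V_\Psi;\Z)$ is a finitely generated $\Z[t^{\pm r}]$-module. A presentation matrix for it has full rank mod $2$, hence full rank over $\Q(t^r)$. So $b_1(V_\Psi)$ is finite. The Wang sequence gives $b_1(\wt U)\leq1+b_1(V_\Psi)$. This bound does not depend on $r$, so we may choose $r\geq b_1(\wt U)$.

The boundary of $\wt U$ has at most $2dr(2n+1)$ components. Those over $\pm M(D_{m_j})$ are cyclic covers, and they have $b_1=1$ because $D_{m_j}$ has trivial Alexander polynomial. Those over the fixed manifold $M(R')$ have total first Betti number at most $Cdr$. Finally $b_3(\wt U)\leq b_1(\wt U)+b_0(\partial\wt U)$, and therefore
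\[
b_2(\wt U)\leq2dr\,e(V)+2b_1(\wt U)+b_0(\partial\wt U).
\]
This proves \eqref{eq: Betti}.

\subsubsection*{Step 3: closing most of the boundary}

The group $\Omega_3^{\mathrm{spin}}(B(\Z_4\times\Z))$ is finite, by the Atiyah--Hirzebruch spectral sequence. Let $\nu$ be its order. We take $\nu$ copies of $U$ and treat their boundary components as follows.

(a) \emph{Components over $M(R')$.} The construction of $U$, applied to $M(R')$, $\psi$ and $r_0$, gives a closed $\Z_4$-spin 3-manifold $L$ with a primitive class in $H^1(L;\Z)$. Only finitely many such $L$ occur for a given pattern and $n$, because $A^n/2^{n+2}A^n$ is finite. For each of them fix a spin null-bordism of $\nu$ copies of $L$ over $B(\Z_4\times\Z)$.

The part of $\partial U$ over $M(R')$ consists of at most $d$ copies of the $(r/r_0)$-fold cyclic cover of $L$. Cap these, in all $\nu$ copies of $U$, with $(r/r_0)$-fold cyclic covers of the fixed null-bordism. The double covers of the caps have total second Betti number at most $Cdr$.

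(b) \emph{Components over $\pm M(D_{m_j})$ with $j<i$.} By Lemma~\ref{lem: surface}, $D_{m_j}$ has a spin filling with $\pi_1=\Z$ and $b_2=2m_j$. Its $q$-fold cyclic cover has $b_2=2qm_j$, and every $\Z_4$-spin structure on the boundary of this cover extends. Use these covers as caps. Their double covers have total second Betti number at most $Cdr\sum_{j<i}m_j$.

(c) \emph{Components over $\pm M(D_{m_j})$ with $j\geq i$.} Write $M=M(D_{m_j})$, and let $M_2$ be its connected double cover. The manifold $\pm M$ lifts to $r$ copies in $V_r$, and $\Psi$ takes the values $\psi_j(t^a\eta^\pm)$, $0\leq a<r$, on their meridians. The preimage in $U$ of one such copy depends on the order of this value:
\[
\begin{array}{c|c|c}
\text{order}&\text{preimage in }U&\chi\text{ on a generator of }H_1\\ \hline
1&d\text{ copies of }\pm M&0\\
2&d\text{ copies of }\pm M&2\\
4&d\text{ copies of }\pm M&\text{odd}\\
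8&d/2\text{ copies of }\pm M_2&\text{odd}
\end{array}
\]
All these spin structures are pulled back from the standard one.

Cap each component in the first row with a trace of 0-surgery. The trace has $b_2=1$, however large $m_j$ is.

In each of the other rows, glue components of opposite orientation to each other in pairs. The $\Z_4$-spin structures can be matched. Indeed $D_{m_j}$ is reversible, so $M$ and $M_2$ have orientation-preserving diffeomorphisms that preserve these spin structures and act by $-1$ on $H_1$.

For $j>i$ no component is left over, since $\psi_j$ is balanced. For $j=i$, since $\psi_i$ is skew, exactly
\[
k=\nu dr\,\bigl|\rho_4^+(\psi_i)-\rho_4^-(\psi_i)\bigr|\geq\frac{dr}{r_0}
\]
components are left. They all belong to the third row and have the same orientation.

\subsubsection*{Step 4: conclusion}

Let $X$ be the resulting $\Z_4$-spin manifold. Gluing along a closed 3-manifold raises $b_2$ by at most the first Betti number of that 3-manifold. So \eqref{eq: Betti} and Step~3 give
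\[
b_2(\wt X)\leq Cdr\Bigl(1+\sum_{j<i}m_j\Bigr).
\]
Theorem~\ref{theo: constraint}, applied to $X$ or to $-X$, gives $b_2(\wt X)\geq dr\,m_i/(2r_0)$. Dividing by $dr$ proves Theorem~\ref{theo: inequality}. \qed

\section{Applications}\label{sec: applications}

\subsection{Two patterns}

The pattern $R_1$ is the figure-eight knot, drawn as the boundary of a disk with two bands of framings $1$ and $-1$. The curves $\eta^\pm$ are the meridians of the two bands. Thus $R_1(J,-J)$ is the knot $K(J)$ of \cite[Example 2.1]{Mi}.

For $R_2$, start from the standard genus two disk-with-bands surface for the unknot, with untwisted bands whose cores $a_1,a_2,b_1,b_2$ form a symplectic basis. Change crossings between $a$-bands and $b$-bands until the Seifert matrix is
\[
\begin{pmatrix}0&B\\B^{T}-I&0\end{pmatrix},\qquad B=\begin{pmatrix}0&-5\\1&5\end{pmatrix}.
\]
Each of $a_1\cup a_2$ and $b_1\cup b_2$ is still a 0-framed unlink. Let $R_2$ be the boundary of this surface, and let $\eta^+$ and $\eta^-$ be the meridians of the $a_1$-band and the $b_1$-band.

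We identify $\Q/\Z_{(2)}$ with the 2-primary part of $\Q/\Z$.

\begin{lem}\label{lem: characters}
Let $R$ be $R_1$ or $R_2$. Then $A\otimes\Q$ is a direct sum of pairwise non-isomorphic simple modules. Each of them can be identified with a quadratic field $F=\Lambda_\Q/(f)$ in which $2$ is inert. Write $p\colon A\to F$ for the projection and $v$ for the 2-adic valuation of $F$. There is a $\Q$-linear map $\lambda\colon F\to\Q$ such that the characters
\[
\psi_c\colon A\to\Q/\Z_{(2)},\qquad\psi_c(x)=\lambda(c\,p(x))\qquad(c\in F)
\]
satisfy the following.
\begin{itemize}
\item[(i)] If $s\geq0$ and $v(c)\geq-s$, then $2^{s+3}\psi_c=0$.
\item[(ii)] If $v(c)\geq2$, then $\psi_c$ is balanced.
\item[(iii)] If $c=1$, then $\psi_c$ is skew.
\end{itemize}
\end{lem}

\begin{proof}
A Seifert matrix $S$ gives the presentation $tS-S^T$ of $A$, with the band meridians as generators.

For $R_1$ we take $S=\left(\begin{smallmatrix}1&1\\0&-1\end{smallmatrix}\right)$. The relations are $t\eta^-=(1-t)\eta^+$ and $\eta^+=(1-t)\eta^-$. Hence $A\cong\Z[\varphi]$, where $\varphi^2=\varphi+1$, with
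\[
t=\varphi^2,\qquad\eta^+=1,\qquad\eta^-=-\varphi^{-1}.
\]
Put $\lambda(x+y\varphi)=y/8$. Then (i) is clear. If $v(c)\geq2$, then $\psi_c$ factors through $A/2A=\mathbb F_4$. There $\varphi^3=1$, so $\eta^-=t\eta^+$, which gives (ii).

The number $8\lambda(\varphi^j)$ is the $j$-th Fibonacci number. Modulo $8$ the Fibonacci numbers have period $12$, and those of even and of odd index are
\[
0,1,3,0,5,7\qquad\text{and}\qquad1,2,5,5,2,1 .
\]
For $c=1$ we get $\rho_8^\pm=2/3$ and $\rho_2^\pm=0$, while $\rho_4^+=0$ and $\rho_4^-=1/3$. This gives (iii).

For $R_2$ the presentation splits as $A=A_+\oplus A_-$, where $A_+$ and $A_-$ are generated by the meridians of the $a$-bands and the $b$-bands. Their orders $f$ are the distinct irreducible polynomials $t^2-5t+5$ and $5t^2-5t+1$. Both are congruent to $t^2-t+1$ mod $4$, so $\mathcal O=\Z_{(2)}[t]/(f)$ is the valuation ring of $F$, with residue field $\mathbb F_4$.

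Since $B$ and $B-I$ have odd determinant, the two meridians form a $\Z_{(2)}$-basis of $A_\pm\otimes\Z_{(2)}$. So this module is free of rank one over $\mathcal O$, generated by $\eta^\pm$. For either summand, identify this generator with $1\in F$ and put $\lambda(x+yt)=y/4$. Then (i) holds, and $\psi_c=0$ when $v(c)\geq2$. The sequence $4\lambda(t^j)$ mod $4$ repeats $0,1,1,0,3,3$, and $p$ vanishes on the other summand. So for $c=1$ one of $\rho_4^\pm$ equals $2/3$, while the other one and $\rho_2^\pm,\rho_8^\pm$ are zero.
\end{proof}

\begin{prop}\label{prop: lower bound}
Let $R$ be $R_1$ or $R_2$, and let $n_0\geq1$. There is a sequence $m_1,m_2,\dots$ with the following property. Let $I$ be a set of $n\geq1$ positive integers, and let $W$ be a spin filling of $K_I=\#_{i\in I}R[m_i]$. Then $b_2(W)>n/2$. If $n\leq n_0$, then $b_2(W)\geq n$.
\end{prop}

\begin{proof}
Choose positive multiples $m_i$ of $3$ inductively so that
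\begin{equation}\label{eq: growth}
m_i>C(n)(1+m_1+\dots+m_{i-1})\quad\text{for all }n\leq\max(n_0,4i).
\end{equation}
Write $I=\{i_1<\dots<i_n\}$ and suppose that $b=b_2(W)<n$. We must show that $n>n_0$ and $b>n/2$.

Apply Lemma~\ref{lem: rank} with $\delta=\dim A\otimes\Q$. For one of the summands $F$, the image of $F^n$ in $H_1(W;\Lambda_\Q)$ has $F$-dimension $s\geq(n-b)/2>0$. The summands are non-isomorphic, so the kernel of $A^n\otimes\Q\to H_1(W;\Lambda_\Q)$ splits according to them. Therefore the vectors $c\in F^n$ for which $\sum_jc_j\,p(x_j)$ vanishes on this kernel form a space of dimension $s$. Choose a non-zero such $c$ with $c_1=\dots=c_{s-1}=0$.

Let $l$ be the largest index at which $v(c_j)-j$ is minimal, and rescale $c$ so that $c_l=1$. Then $l\geq s$, and
\[
v(c_j)\geq2\quad(j>l),\qquad v(c_j)\geq-(n-1)\quad(j<l).
\]
By Lemma~\ref{lem: characters}, Theorem~\ref{theo: inequality} applies to $(\psi_{c_1},\dots,\psi_{c_n})$ at the index $l$. It gives $m_{i_l}\leq C(n)(1+\sum_{j<l}m_{i_j})$. By \eqref{eq: growth} we must have $n>n_0$ and $n>4i_l\geq4s\geq2(n-b)$, as required.
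\end{proof}

\subsection{Applications to knots of order two}

\begin{proof}[Proof of Theorem~\ref{theo: torsion}]
Apply Proposition~\ref{prop: lower bound} to $R_1$ with $n_0=4g$. Divide the positive integers into blocks $I_1,I_2,\dots$ of size $2g$, and put $K_a=K_{I_a}$. A non-empty sum $K$ of distinct $K_a$'s is a knot $K_I$ for which $n=|I|$ is a positive multiple of $2g$.

Miller \cite[Example 2.1, Proposition 2.2]{Mi} shows that for a reversible knot $J$, the knot $R_1(J,-J)$ is strongly negative amphichiral. She also shows that it can be made smoothly slice by changing one positive crossing, and likewise by changing one negative crossing. Taking connected sums gives (ii) and (iii).

Since $D$ is topologically slice, $K$ is topologically concordant to the sum of $n$ figure-eight knots. This sum is slice because $n$ is even. In particular $K$ has Arf invariant zero, and Lemma~\ref{lem: surface} gives a spin filling with $b_2=2g_4(K)$. If $n\leq4g$, Proposition~\ref{prop: lower bound} yields $g_4(K)\geq n/2\geq g$. Otherwise it yields $g_4(K)>n/4>g$. This proves (i).

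Finally, change a positive crossing in $g$ of the summands of $K_a$ and a negative crossing in the other $g$. This gives an immersed disk with $g$ double points of each sign. Tubing them in pairs of opposite sign gives an embedded surface of genus $g$. Hence $g_4(K_a)=g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo: spin}]
By Lemma~\ref{lem: surface}, a surface of genus $g'$ gives a spin filling of $K_a$ with $b_2=2g'+b_2(X)$. By Proposition~\ref{prop: lower bound} this number is at least $2g$.
\end{proof}

\subsection{Applications to bipolar knots}

\begin{proof}[Proof of Theorem~\ref{theo: bipolar}]
Let $O$ be the unknot. For every $J$, the knot $R_2(J,O)$ is smoothly slice, by surgery on its Seifert surface along the 0-framed unlink $b_1\cup b_2$. In the same way $R_2(O,J)$ is smoothly slice. Since $D_m$ is topologically slice, so is $R_2[m]$.

For bipolarity we argue as in \cite[Example 3.6]{CHH}. The knot $D$, and hence $D_m$, is $h$-positive for all $h$ \cite[Corollary 3.7]{CHH}. A satellite with slice pattern knot and $h$-positive companion is $h$-positive \cite[Corollary 3.4]{CHH}. Now $R_2[m]$ is a satellite with pattern knot $R_2(O,-D_m)$ and companion $D_m$. Its mirror image is a satellite whose pattern knot is the mirror image of $R_2(D_m,O)$ and whose companion is again $D_m$. So $R_2[m]$ is $h$-bipolar for all $h$, and so is any connected sum of such knots.

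Cutting the $a_1$-band and attaching it again without the companion gives a genus one cobordism from $R_2[m]$ to the slice knot $R_2(O,-D_m)$. Thus $g_4(R_2[m])\leq1$.

Take the sequence of Proposition~\ref{prop: lower bound} for $R_2$, and put $L_n=R_2[m_1]\#\cdots\#R_2[m_n]$, with $L_0=O$. Lemma~\ref{lem: surface} and the proposition give $g_4(L_n)>n/4$ for $n\geq1$. On the other hand $g_4(L_{n+1})\leq g_4(L_n)+1$. Hence every positive integer occurs as $g_4(L_n)$ for some $n$.
\end{proof}

\end{document}
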